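\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title{Can a binary vector space be paired off\\ with prescribed differences?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k\ge2$ and $m=2^{k-1}$, and let $d_1,\ldots,d_m$ be nonzero vectors in
$\bbF_2^k$ with sum zero. Balister, Gy\H{o}ri and Schelp conjectured that
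$\bbF_2^k$ can be partitioned into $m$ pairs whose differences are
$d_1,\ldots,d_m$. We prove this conjecture. Each such partition is given a
sign, according to the parity of its number of crossings, and we show that in
suitable coordinates the sum of the signs is an odd multiple of $2^{m-1}$.
It follows that the binary simplex code of dimension $k$ is a functional
$2^{k-1}$-batch code, as conjectured by Zhang, Etzion and Yaakobi. The proof
adapts the orbit method with which Postnikov and Sagan found the power of two
dividing a weighted Catalan number.
\end{abstract}

\section{Introduction}

A classical theorem of M.~Hall describes the possible differences between two
orderings of an abelian group.

\begin{theorem}[\cite{hall}]
\label{hall}
Let $A$ be an abelian group of order $n$, and let $d_1,\ldots,d_n\in A$ have
sum zero. Then there are orderings $a_1,\ldots,a_n$ and $b_1,\ldots,b_n$ of
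$A$ such that $b_i-a_i=d_i$ for all $i$.
\end{theorem}

Here one copy of $A$ is matched with another. Much less is known when a
single copy has to be matched with itself. In this paper we solve that
problem for elementary abelian $2$-groups.

Fix $k\ge2$, and put $V=\bbF_2^k$ and $m=2^{k-1}$. Let $d=(d_1,\ldots,d_m)$
be a sequence of nonzero vectors in $V$, with repetitions allowed. A
{\it $d$-pairing\/} is a sequence of pairs
$$
P=(\{a_1,b_1\},\ldots,\{a_m,b_m\})
$$
which partition $V$ and satisfy $a_i+b_i=d_i$ for all $i$. The elements of
$V$ add up to zero, so a $d$-pairing can only exist if the $d_i$ do as well.
Balister, Gy\H{o}ri and Schelp proposed that there is no other obstruction.

\begin{conjecture}[\cite{bgs}]
\label{bgs}
If $d_1+\cdots+d_m=0$, then there is a $d$-pairing.
\end{conjecture}

They verified this for $k\le5$. If some hyperplane of $V$ contains none of
the $d_i$, then the conjecture follows from Theorem~\ref{hall}.
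Kov\'acs~\cite{kov} proved it when the $d_i$ take at most $k-2\log_2k-1$
distinct values, and also, for large $k$, when a proportion at least
$1/2+\varepsilon$ of them are equal. Recently Zabokritskiy
(Yohananov)~\cite{zab}, and Kreindel and Zabokritskiy~\cite{kz}, used the
exact power of two dividing certain permanents of character matrices to go
beyond Hall's theorem in special configurations, the problems with two, four
and eight ``holes.''

We will count $d$-pairings with signs. Order $V$ by identifying
$(x_1,\ldots,x_k)$ with the integer $x_1+2x_2+\cdots+2^{k-1}x_k$. Two pairs
$\{a<b\}$ and $\{a'<b'\}$ {\it cross\/} if $a<a'<b<b'$ or $a'<a<b'<b$. Let
$\sgn(P)$ be $1$ or $-1$ according as $P$ has an even or an odd number of
crossings. If $a_i<b_i$ for all $i$, this is also the sign of the permutation
$a_1,b_1,\ldots,a_m,b_m$ of $V$. Define
$$
S_d=\sum_P \sgn(P),
$$
where $P$ runs over all $d$-pairings. Note that $S_d$ does not change when
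the terms of $d$ are rearranged.

These signs are the ones that occur in a Pfaffian. Let $M_i$ be the
skew-symmetric matrix, with rows and columns indexed by $V$, whose entry in
position $(x,y)$ for $x<y$ is $1$ if $x+y=d_i$ and $0$ otherwise. The next
proposition is immediate from the expansion of a Pfaffian as a sum over
perfect matchings, for which see Stembridge~\cite[Section 2]{ste}.

\begin{proposition}
\label{pf}
The number $S_d$ is the coefficient of $t_1t_2\cdots t_m$ in
$\Pf(t_1M_1+\cdots+t_mM_m)$.\qed
\end{proposition}

For example, take $k=3$ and $d=(1,1,2,2)$, writing vectors as integers. The
partitions with these differences are
$$
\{0,1\},\{2,3\},\{4,6\},\{5,7\}
\qquad\text{and}\qquad
\{4,5\},\{6,7\},\{0,2\},\{1,3\}.
$$
Each has one crossing and gives rise to four $d$-pairings, so $S_d=-8$.

Write $\xi(n)$ for the exponent of $2$ in a rational number $n$, with
$\xi(0)=\infty$, and write $s(n)$ for the number of ones in the binary
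expansion of a positive integer $n$. Legendre's formula says that
$\xi(n!)=n-s(n)$. Our main result, Theorem~\ref{main}, gives two conditions
on $d$ under which
$$
\xi(S_d)=\xi(m!)=m-1.
$$
The first is that the $d_i$ sum to zero, and the second can always be
arranged by a change of basis. So Conjecture~\ref{bgs} follows.

The method comes from the work of Postnikov and Sagan~\cite{ps} on weighted
Catalan numbers, which extends an argument of Deutsch and Sagan~\cite{ds}.
They split a weighted sum into orbits of the symmetry group of a complete
binary tree. The weight of each orbit is its size times a member of a class
of functions that is closed under a symmetrized product, and an odd number of
orbits carry the least power of two. We follow the same plan, with signed
permutation matrices in place of their functions. We also use an idea from
Thomas's work on circulant determinants~\cite{tho}: when a coefficient is
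expanded in power sums, a single term may have smaller valuation than all the
others.

Conjecture~\ref{bgs} is closely related to a problem in coding theory. In the
binary simplex code there is one server for each nonzero vector of $V$, and a
request for a vector can be served by any set of servers with that sum. Zhang,
Etzion and Yaakobi conjectured that this code is a {\it functional
$2^{k-1}$-batch code}, which means the following.

\begin{conjecture}[\cite{zey}]
\label{zey}
For any nonzero $r_1,\ldots,r_m\in V$ there are pairwise disjoint sets
$R_1,\ldots,R_m\subseteq V\setminus\{0\}$ such that the elements of $R_i$ sum
to $r_i$.
\end{conjecture}

Yohananov and Yaakobi~\cite{yy} showed that about $5m/6$ requests can always
be served. Hollmann, Khathuria, Riet and Skachek~\cite{hkrs} used
Theorem~\ref{hall} to settle the case where all the requests lie outside a
hyperplane. We will obtain the full conjecture, with sets of size at most two.

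\section{The main theorem}

Let $e_1,\ldots,e_k$ be the standard basis of $V$, and let $x\cdot y\in\bbF_2$
be the usual dot product. The {\it height\/} of a nonzero vector is the
position of its last nonzero coordinate. Write $h_i$ for the height of $d_i$.

\begin{theorem}
\label{main}
Suppose that
\begin{enumerate}
\item $d_1+\cdots+d_m=0$, and
\item for every $h$, the number of indices $i$ with $h_i=h$ is even.
\end{enumerate}
Then
$$
\xi(S_d)=m-1.
$$
\end{theorem}

If either condition fails, then $S_d=0$. We have already seen this for the
first. For the second, translation by $e_h$ is an even permutation of $V$
which reverses the order of the $i$th pair exactly when $h_i=h$. If this
happens for an odd number of $i$, then the translation is a sign-reversing
bijection on the $d$-pairings.

To prove the theorem, we place the $M_i$ in a larger family, the real Pauli
matrices. For $u=(a,c)\in V\times V$, let $M(u)$ be the matrix indexed by $V$
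with entries
$$
M(u)_{x,y}=
\begin{cases}
(-1)^{c\cdot x}&\text{if $y=x+a$,}\\
0&\text{otherwise.}
\end{cases}
$$
Since $x<x+d_i$ exactly when $e_{h_i}\cdot x=0$, we have
$M_i=M(d_i,e_{h_i})$. For $u=(a,c)$ and $u'=(a',c')$ put
$$
\omega(u,u')=c\cdot a'+c'\cdot a.
$$
This is a symmetric bilinear form over $\bbF_2$ with $\omega(u,u)=0$.
Multiplying out gives
\begin{equation}
\label{mult}
M(u)M(u')=(-1)^{c'\cdot a}M(u+u')=(-1)^{\omega(u,u')}M(u')M(u).
\end{equation}
We also have
\begin{equation}
\label{trace}
\tr M(u)=
\begin{cases}
2m&\text{if $u=0$,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Let $\cF$ be the set consisting of the zero matrix and all the matrices
$\pm M(u)$.

\begin{lemma}
\label{closed}
The set $\cF$ is closed under multiplication and under the operation
$$
\langle X,Y\rangle=\frac{XY+YX}{2}.
$$
More precisely, $\langle M(u),M(u')\rangle$ equals $\pm M(u+u')$ if
$\omega(u,u')=0$, and equals $0$ otherwise.
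\end{lemma}

\begin{proof}
By~\eqref{mult}, the product $M(u)M(u')$ is $\pm M(u+u')$. Its two factors
commute if $\omega(u,u')=0$ and anticommute otherwise.
\end{proof}

We will expand the Pfaffian of Proposition~\ref{pf} about the matrix
$J=M(e_k,e_k)$. This is a skew-symmetric signed permutation matrix, so
$\Pf(J)=\pm1$ and $J^{-1}=-J$. Put
$$
N_i=J^{-1}M_i=\pm M(u_i),
\qquad\text{where}\qquad
u_i=(d_i+e_k,\ e_{h_i}+e_k).
$$
For a subset $B$ of $[m]=\{1,\ldots,m\}$, let $u_B=\sum_{i\in B}u_i$.

Suppose that $B$ has $r\ge1$ elements, and let $\cW_B$ be the set of $r!$
words in which each element of $B$ appears once. The {\it weight\/} of a word
$w=w_1\cdots w_r$ is the matrix
$$
\wt(w)=N_{w_1}\cdots N_{w_r}.
$$
Write $r$ as a sum of $s(r)$ distinct powers of two. For each of these
powers, in decreasing order from left to right, draw a complete binary tree
with that many leaves. We think of a word as being written on the leaves of
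this forest. Let $G_r$ be the group of permutations of the leaves generated
by the exchanges of the two subtrees below an internal vertex. It acts on
$\cW_B$ by permuting positions, and an orbit is a labeled forest in which
left and right children are no longer distinguished.

Call an orbit $\cO$ {\it good\/} if, at every internal vertex, the sets of
labels $L$ and $R$ on its two subtrees satisfy $\omega(u_L,u_R)=0$. Define
$\wt(\cO)=\sum_{w\in\cO}\wt(w)$.

\begin{lemma}
\label{orbit}
Every orbit $\cO$ of $G_r$ on $\cW_B$ has size $2^{r-s(r)}$, and
$$
\wt(\cO)=\#\cO\cdot\rho(\cO),
$$
where $\rho(\cO)=\pm M(u_B)$ if $\cO$ is good and $\rho(\cO)=0$ otherwise.
\end{lemma}

\begin{proof}
Define $\rho(\cO)=\wt(\cO)/\#\cO$. First let $r$ be a power of two, so that
there is only one tree, and use induction on $r$. If $B=\{i\}$, then the only
orbit is good and $\rho(\cO)=N_i$. If $r\ge2$, take a word in $\cO$ and let
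$\cO'$ and $\cO''$ be the $G_{r/2}$-orbits of its two halves. Then $\cO$
consists of the words $w'w''$ and $w''w'$ with $w'\in\cO'$ and $w''\in\cO''$.
These words are all distinct, because $w'$ and $w''$ use different letters.
Hence $\#\cO=2\cdot\#\cO'\cdot\#\cO''=2^{r-1}$ and
$$
\wt(\cO)=\wt(\cO')\wt(\cO'')+\wt(\cO'')\wt(\cO').
$$
It follows that $\rho(\cO)=\langle\rho(\cO'),\rho(\cO'')\rangle$, and
Lemma~\ref{closed} completes the induction.

For general $r$, an orbit is the set of concatenations of one word from each
of $s(r)$ orbits, one for each tree. It is good exactly when all of these
are. Its size, its weight and its value of $\rho$ are the corresponding
products, so the result follows from~\eqref{mult}.
\end{proof}

Summing over the orbits, we obtain
\begin{equation}
\label{words}
\sum_{w\in\cW_B}\wt(w)=2^{r-s(r)}\,c_B\,M(u_B),
\end{equation}
where $c_B$ is an integer with the same parity as the number of good orbits.
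We will only need to know this parity for $B=[m]$.

\begin{lemma}
\label{odd}
If condition 2 of Theorem~\ref{main} holds, then the number of good orbits
of $G_m$ on $\cW_{[m]}$ is odd.
\end{lemma}

\begin{proof}
Renumber the $d_i$ so that $h_1\le h_2\le\cdots\le h_m$. By condition~2 we
then have $h_{2j-1}=h_{2j}$ for $1\le j\le m/2$. Call $\{2j-1,2j\}$ the $j$th
{\it couple}, and put
$$
z_j=u_{2j-1}+u_{2j}=(d_{2j-1}+d_{2j},\ 0).
$$
The vector $d_{2j-1}+d_{2j}$ vanishes in all positions from $h_{2j}$ onward.
So its dot product with $e_{h_i}+e_k$ is zero whenever $i\ge2j-1$. Since
every $z_l$ has second component zero, we get
\begin{equation}
\label{orth}
\omega(z_j,u_i)=0\quad\text{for $i\ge2j-1$},
\qquad\qquad
\omega(z_j,z_l)=0\quad\text{for all $l$}.
\end{equation}

As $m$ is a power of two, an orbit is a single labeled tree. For
$0\le j\le m/2$, let $\cG_j$ be the set of good orbits in which each of the
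first $j$ couples labels two sibling leaves. Thus $\cG_0$ is the set of all
good orbits. We claim that $\#\cG_{j-1}\equiv\#\cG_j\pmod2$ for $j\ge1$.

Take an orbit in $\cG_{j-1}$ and interchange the labels $2j-1$ and $2j$. The
first $j-1$ couples remain siblings. To see that the new orbit is good,
consider an internal vertex whose subtrees carry the label sets $L$ and $R$.
If it is the parent of one of the first $j-1$ couples, then $L$ and $R$ do
not change. Otherwise each of these couples lies inside $L$, inside $R$, or
outside both. So each of $u_L$ and $u_R$ is a sum of some $z_l$ with $l<j$
and some $u_i$ with $i\ge2j-1$. By~\eqref{orth} we have
$\omega(z_j,u_L)=\omega(z_j,u_R)=0$. The interchange adds either $0$ or $z_j$
to each of $u_L$ and $u_R$, and so it preserves $\omega(u_L,u_R)$.

We therefore have an involution on $\cG_{j-1}$. If $2j-1$ and $2j$ are
siblings, then the orbit is fixed. If they are not, then the sibling of
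$2j-1$ changes and the orbit is moved. So the set of fixed points is $\cG_j$,
which proves the claim.

It remains to count $\cG_{m/2}$. Every orbit in which all the couples are
siblings is good. Indeed, at the parent of the $j$th couple we have
$\omega(u_{2j-1},u_{2j})=\omega(u_{2j-1},z_j)=0$, and at any higher vertex
both $u_L$ and $u_R$ are sums of vectors $z_l$. Regarding each couple as one
letter identifies these orbits with the orbits of $G_{m/2}$ on the
arrangements of $m/2$ letters. Hence
$$
\#\cG_{m/2}=\frac{(m/2)!}{2^{m/2-1}},
$$
which is odd by Legendre's formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $T=\sum_it_iM_i$ and $X=J^{-1}T=\sum_it_iN_i$. The Pfaffian is
homogeneous of degree $m$ in the entries of its matrix, so the part of
$\Pf(J+T)$ of degree $m$ in the $t_i$ is $\Pf(T)$. By Proposition~\ref{pf},
then, $S_d$ is the coefficient of $t_1\cdots t_m$ in $\Pf(J+T)$. In
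$\bbQ[[t_1,\ldots,t_m]]$ we have
\begin{equation}
\label{exp}
\frac{\Pf(J+T)}{\Pf(J)}
=\exp\left(\sum_{r\ge1}\frac{(-1)^{r-1}}{2r}\tr X^r\right),
\end{equation}
because both sides have constant term $1$ and square $\det(I+X)$.

For a nonempty set $B\subseteq[m]$, let $\kappa_B$ be the coefficient of
$\prod_{i\in B}t_i$ in the series inside the exponential. Extracting the
coefficient of $t_1\cdots t_m$ in~\eqref{exp} gives
\begin{equation}
\label{partitions}
S_d=\pm\sum_{\pi}\ \prod_{B\in\pi}\kappa_B,
\end{equation}
where $\pi$ runs over the set partitions of $[m]$. If $\#B=r$,
then~\eqref{words} and~\eqref{trace} show that
$$
\kappa_B=\frac{(-1)^{r-1}}{2r}\sum_{w\in\cW_B}\tr\wt(w)=
\begin{cases}
\displaystyle(-1)^{r-1}\,\frac mr\,2^{r-s(r)}\,c_B&\text{if $u_B=0$,}\\[8pt]
0&\text{otherwise.}
\end{cases}
$$

Suppose that $r<m=2^{k-1}$. Then $r$ has at most $k-1$ binary digits, of
which the lowest $\xi(r)$ are zero. So $s(r)+\xi(r)\le k-1$, and
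$$
\xi(\kappa_B)\ge k-1-\xi(r)+r-s(r)\ge r.
$$
Consequently every partition with at least two blocks contributes a term with
$\xi\ge m$ to~\eqref{partitions}.

Now take $B=[m]$. Since $m$ is even, conditions 1 and 2 give
$$
u_{[m]}=\Bigl(\sum_id_i,\ \sum_ie_{h_i}\Bigr)=0.
$$
Thus $\kappa_{[m]}=-2^{m-1}c_{[m]}$, and $c_{[m]}$ is odd by Lemma~\ref{odd}.
So exactly one term of~\eqref{partitions} has $\xi=m-1$, while all the others
have $\xi\ge m$. Therefore $\xi(S_d)=m-1$.
\end{proof}

To apply the theorem, we must show that its second condition is only a matter
of choosing coordinates.

\begin{lemma}
\label{basis}
Given a sequence of an even number of nonzero vectors in a finite vector
space $U$ over $\bbF_2$, there is an ordered basis of $U$ with respect to
which each height occurs an even number of times.
\end{lemma}

\begin{proof}
We use induction on $\dim U$, the case $U=0$ being trivial. If $U\ne0$, then
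$U$ has an odd number of nonzero vectors. They cannot all occur an odd number
of times in the sequence, since its length is even. Choose $a\ne0$ which
occurs an even number of times, possibly not at all.

The terms different from $a$ are even in number, and they have nonzero images
in $U/\{0,a\}$. By induction, this quotient has a suitable basis for these
images. Lift that basis to $U$ and put $a$ in front of it. The terms of
height $1$ are now those equal to $a$, and the height of any other term is
one more than the height of its image.
\end{proof}

We can now prove Conjectures~\ref{bgs} and~\ref{zey}. It is known that the
first implies the second, but we include the short argument.

\begin{corollary}
Let $k\ge2$ and $m=2^{k-1}$.
\begin{enumerate}
\item If $d_1,\ldots,d_m$ are nonzero vectors in $\bbF_2^k$ with sum zero,
then there is a $d$-pairing. In fact, there are at least $2^{m-1}$ of them.
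\item For any nonzero $r_1,\ldots,r_m\in\bbF_2^k$ there are pairwise disjoint
sets $R_1,\ldots,R_m$ of nonzero vectors, each of size at most two, such that
the elements of $R_i$ sum to $r_i$.
\end{enumerate}
\end{corollary}

\begin{proof}
Applying an invertible linear map to $d$ does not change the number of
$d$-pairings, and it preserves the condition that the sum is zero. So by
Lemma~\ref{basis} we may assume both hypotheses of Theorem~\ref{main}. Then
$S_d$ is an odd multiple of $2^{m-1}$. Since each $d$-pairing contributes
$\pm1$ to $S_d$, the first statement follows.

For the second, let $\sigma=r_1+\cdots+r_m$. If every $r_i$ were equal to
$\sigma$, we would have $r_i=\sigma=m\sigma=0$. So we may assume that
$r_1\ne\sigma$. The sequence $d=(r_1+\sigma,r_2,\ldots,r_m)$ then has nonzero
terms and sum zero, and so there is a $d$-pairing. After translating all of
its pairs by a common vector, we may assume that the first pair contains
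$r_1$. Take $R_1=\{r_1\}$, and for $i\ge2$ let $R_i$ be the set of nonzero
elements of the $i$th pair.
\end{proof}

\section{An open problem}

The corresponding question for cyclic groups is called the {\it seating
couples problem}. In this section $m$ is any positive integer and $n=2m+1$.
Preissmann and Mischler proved the following result, and Karasev and
Petrov~\cite{kp} gave other proofs.

\begin{theorem}[\cite{pm}]
Let $n$ be prime, and let $d_1,\ldots,d_m$ be positive integers prime to $n$.
Then the nonzero residues modulo $n$ can be partitioned into pairs with
differences $\pm d_1,\ldots,\pm d_m$.
\end{theorem}

Bacher conjectured that the same holds for every odd $n$; see~\cite{kp,ks}.
His analogous conjecture for even moduli was proved by Kohen and Sadofschi
Costa~\cite{ks}. An expansion like~\eqref{partitions} handles prime powers.
No orbits are needed here, because the matrices involved commute.

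\begin{proposition}
The same conclusion holds when $n$ is a power of an odd prime $p$.
\end{proposition}

\begin{proof}
Let $C$ be the permutation matrix of $x\mapsto x+1$ modulo $n$. Put
$J=C-C^{-1}$ and $T=\sum_it_i(C^{d_i}-C^{-d_i})$, and let $J'$ and $T'$ be
obtained by deleting row and column $0$. The coefficient of $t_1\cdots t_m$
in $\Pf(J'+T')$ is a signed count of the required partitions, so it suffices
to show that it is nonzero.

Let $\zeta$ be a primitive $n$th root of unity, and let
$f_i(x)=(x^{d_i}-x^{-d_i})/(x-x^{-1})$. This is a Laurent polynomial with
integer coefficients which satisfies $f_i(x)=f_i(x^{-1})$ and $f_i(1)=d_i$.
The circulant matrix $J+T$ has eigenvalues
$(\zeta^j-\zeta^{-j})(1+\sum_it_if_i(\zeta^j))$ for $0\le j<n$. The one with
$j=0$ vanishes, and the principal minors of order $n-1$ are all equal. So the
product of the other eigenvalues is $n\det(J'+T')$. It follows that
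$\Pf(J')\ne0$ and
\begin{equation}
\label{cyclic}
\frac{\Pf(J'+T')}{\Pf(J')}=\prod_{j=1}^m\Bigl(1+\sum_it_if_i(\zeta^j)\Bigr).
\end{equation}

For $B\subseteq[m]$ write $d_B=\prod_{i\in B}d_i$. If $\#B=r\ge1$, then the
coefficient of $\prod_{i\in B}t_i$ in the logarithm of~\eqref{cyclic} is
$$
(-1)^{r-1}(r-1)!\sum_{j=1}^m\prod_{i\in B}f_i(\zeta^j)
=(-1)^{r-1}(r-1)!\,\frac{n\gamma_B-d_B}{2}
$$
for some integer $\gamma_B$. The terms involving $d_B$ are the corresponding
coefficients of $-\frac12\log(1+\sum_id_it_i)$. Hence the coefficient of
$t_1\cdots t_m$ in~\eqref{cyclic} is
$$
\sum\ q!\binom{-1/2}{q}d_R\ \prod_{j=1}^{l}
(-1)^{r_j-1}(r_j-1)!\,\frac{n\gamma_{B_j}}{2}.
$$
The sum is over all collections $\{B_1,\ldots,B_l\}$ of disjoint nonempty
subsets of $[m]$, where $r_j=\#B_j$, the set $R$ is the complement of their
union, and $q=\#R$.

The number $\binom{-1/2}{q}=(-1/4)^q\binom{2q}{q}$ has denominator prime to
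$p$. For $q=m$ its numerator is also prime to $p$, by Lucas's theorem. So the
term with $l=0$ contains exactly the same power of $p$ as $m!$. For $l\ge1$,
put $m_j=m-r_1-\cdots-r_{j-1}$. Then
$$
q!\prod_{j=1}^l(r_j-1)!\,n=m!\prod_{j=1}^l\frac{n}{r_j\binom{m_j}{r_j}}.
$$
The reciprocal of $r_j\binom{m_j}{r_j}$ is
$\int_0^1x^{r_j-1}(1-x)^{m_j-r_j}\,dx$. So $r_j\binom{m_j}{r_j}$ divides
$\lcm(1,\ldots,m)$, which is not a multiple of the prime power $n$. Thus
every term with $l\ge1$ contains a higher power of $p$ than $m!$ does, and
the sum is nonzero.
\end{proof}

When $n$ has two distinct prime factors, it divides $\lcm(1,\ldots,m)$ and
the last step breaks down. We do not know whether the coefficient of
$t_1\cdots t_m$ in~\eqref{cyclic} can then vanish for differences prime to
$n$. A proof that it cannot would establish Bacher's conjecture for all odd
$n$.

\begin{small}
\begin{thebibliography}{99}

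\bibitem{bgs}
P.~N. Balister, E.~Gy\H{o}ri and R.~H. Schelp, Coloring vertices and edges of
a graph by nonempty subsets of a set, {\it European J. Combin.} {\bf 32}
(2011), 533--537.

\bibitem{ds}
E.~Deutsch and B.~E. Sagan, Congruences for Catalan and Motzkin numbers and
related sequences, {\it J. Number Theory\/} {\bf 117} (2006), 191--215.

\bibitem{hall}
M.~Hall, Jr., A combinatorial problem on abelian groups, {\it Proc. Amer.
Math. Soc.} {\bf 3} (1952), 584--587.

\bibitem{hkrs}
H.~D.~L. Hollmann, K.~Khathuria, A.-E. Riet and V.~Skachek, On some batch
code properties of the simplex code, {\it Des. Codes Cryptogr.} {\bf 91}
(2023), 1595--1605.

\bibitem{kp}
R.~N. Karasev and F.~V. Petrov, Partitions of nonzero elements of a finite
field into pairs, {\it Israel J. Math.} {\bf 192} (2012), 143--156.

\bibitem{ks}
D.~Kohen and I.~Sadofschi Costa, On a generalization of the seating couples
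problem, {\it Discrete Math.} {\bf 339} (2016), 3017--3019.

\bibitem{kov}
B.~Kov\'acs, Finding a perfect matching of $\bbF_2^n$ with prescribed
differences, arXiv preprint (2023).

\bibitem{kz}
A.~Kreindel and A.~L. Zabokritskiy (Yohananov), Prescribed-difference
matchings with four and eight holes: Fourier filters for compatible
boundaries, arXiv:2608.27547 (2026).

\bibitem{ps}
A.~Postnikov and B.~E. Sagan, What power of two divides a weighted Catalan
number?, {\it J. Combin. Theory Ser. A\/} {\bf 114} (2007), 970--977.

\bibitem{pm}
E.~Preissmann and M.~Mischler, Seating couples around the King's table and a
new characterization of prime numbers, {\it Amer. Math. Monthly\/} {\bf 116}
(2009), 268--272.

\bibitem{ste}
J.~R. Stembridge, Nonintersecting paths, Pfaffians, and plane partitions,
{\it Adv. Math.} {\bf 83} (1990), 96--131.

\bibitem{tho}
H.~Thomas, The number of terms in the permanent and the determinant of a
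generic circulant matrix, {\it J. Algebraic Combin.} {\bf 20} (2004), 55--60.

\bibitem{yy}
L.~Yohananov and E.~Yaakobi, Almost optimal construction of functional batch
codes using extended simplex codes, {\it IEEE Trans. Inform. Theory\/}
{\bf 68} (2022), 6434--6451.

\bibitem{zab}
A.~L. Zabokritskiy (Yohananov), Perfect matchings with prescribed differences
beyond Hall: the two-hole problem, arXiv:2607.08630 (2026).

\bibitem{zey}
Y.~Zhang, T.~Etzion and E.~Yaakobi, Bounds on the length of functional PIR
and batch codes, {\it IEEE Trans. Inform. Theory\/} {\bf 66} (2020),
4917--4934.

\end{thebibliography}
\end{small}

\end{document}
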